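\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tcolorbox}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}[section]
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\spa}{\mathrm{spa}}
\newcommand{\light}{\mathrm{light}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Instance-Optimal Euclidean Spanners:\\ Any Constant Slack Suffices, and Some Is Necessary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algorithm is \emph{$(c,\kappa)$-instance optimal} if, for every finite $X\subset\R^d$, it returns a $(1+c\eps)$-spanner that costs at most $\kappa$ times as much as the best $(1+\eps)$-spanner of $X$. Le, Solomon, Than, T\'oth and Zhang (FOCS 2024) achieved $\kappa=O(1)$ with $c=2^{O(\log^*(d/\eps))}$, simultaneously for the number of edges and for the weight. They asked whether $c$ can be made independent of $\eps$, and whether $c=1$ is possible. We answer both questions, for both cost measures.
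\begin{itemize}
\item Both $c$ and $\kappa$ can be \emph{absolute constants}. For fixed $d$ the running time remains $\eps^{-O(d)}n\log^2 n$.
\item For every $\gamma\in(0,1/2]$, one can achieve $c=1+\gamma$ and $\kappa=\gamma^{-O(d)}$ in polynomial time.
\item For $c=1$ and every fixed $d\ge4$, it is NP-hard to achieve any constant $\kappa$.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $X$ be a set of $n$ points in $\R^d$. A graph $H$ on $X$ with Euclidean edge lengths is a \emph{$(1+\eps)$-spanner} if $\dist_H(s,t)\le(1+\eps)\|st\|$ for all $s,t\in X$. We identify $H$ with its edge set. Its two standard costs are the number of edges $|H|$ (\emph{sparsity}) and the total length $\|H\|$ (\emph{lightness}). Let $E_\spa$ and $E_\light$ be $(1+\eps)$-spanners minimizing these costs.

\paragraph{Existential optimality.} The greedy spanner~\cite{ADD} has $\eps^{-O(d)}n$ edges and weighs $\eps^{-O(d)}$ times a minimum spanning tree~\cite{Smid,BLW}. Some point sets require bounds of this form~\cite{LS}. On other point sets, even in the plane, the greedy spanner is worse than the optimum by a power of $1/\eps$~\cite{LST}.

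\paragraph{Instance optimality.} Le, Solomon, Than, T\'oth and Zhang~\cite{LST} therefore proposed to compete with the optimum of each input. An algorithm that receives $X$ and $\eps$ is \emph{$(c,\kappa)$-instance optimal} for sparsity if it outputs a $(1+c\eps)$-spanner $H$ with $|H|\le\kappa|E_\spa|$. For lightness the requirement is $\|H\|\le\kappa\|E_\light\|$. One cannot remove $c$ by rescaling $\eps$, since that changes the optimum. They posed two questions.

\begin{tcolorbox}
\begin{question}[\cite{LST}]\label{q:exact}
Is $(1,O_d(1))$-instance optimality achievable in polynomial time, for either cost?
\end{question}
\begin{question}[\cite{LST}]\label{q:bi}
Is at least $(O_d(1),O_d(1))$-instance optimality achievable?
\end{question}
\end{tcolorbox}

Their main theorem gives, for each $k\ge1$ and for both costs at once,
\[c=2^{O(k)},\qquad \kappa=O\big(\log^{(k)}(1/\eps)+\log^{(k-1)}d\big).\]
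In particular, $\kappa=O(1)$ comes with $c=2^{O(\log^*(d/\eps))}$. To our knowledge this is the best previous bound, and both questions have remained open.

\subsection{Our Contribution}

\paragraph{Main results.} Our first theorem removes the tradeoff and answers Question~\ref{q:bi}, with constants that do not even depend on $d$. As in the analysis of~\cite{LST}, $\eps$ is assumed to be small. Our algorithms work on the real RAM.

\begin{theorem}[Absolute constants]\label{thm:abs}
There are absolute constants $c,\kappa,\eps_0>0$ such that, given $X\subset\R^d$ and $\eps\le\eps_0$, one can compute in $\mathrm{poly}(n,d)$ time a $(1+c\eps)$-spanner $H$ with
\[|H|\le\kappa|E_\spa|\qquad\text{and}\qquad\|H\|\le\kappa\|E_\light\|.\]
Such a spanner can also be computed in $(d/\eps)^{O(d)}n\log^2n$ time.
\end{theorem}

If $\kappa$ may depend on $d$, then $c$ can be arbitrarily close to $1$.

\begin{theorem}[Arbitrarily small slack]\label{thm:gamma}
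Given $X\subset\R^d$, $\eps\in(0,1)$ and $\gamma\in(0,1/2]$, one can compute in $\mathrm{poly}(n,d,1/\gamma)$ time a $(1+(1+\gamma)\eps)$-spanner $H$ with
\[|H|\le\gamma^{-O(d)}|E_\spa|\qquad\text{and}\qquad\|H\|\le\gamma^{-O(d)}\|E_\light\|.\]
\end{theorem}

\paragraph{Hard instances.} The remaining slack cannot be removed: the answer to Question~\ref{q:exact} is negative unless $\mathrm P=\mathrm{NP}$.

\begin{theorem}[Slack is necessary]\label{thm:hard}
Fix $d\ge4$, $\beta>0$ and $\kappa\ge1$. Unless $\mathrm P=\mathrm{NP}$, no algorithm with running time polynomial in the input size and in $1/\eps$ is $(1+\eps^\beta,\kappa)$-instance optimal in $\R^d$, for either cost. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, the same holds for $\kappa=\log^a(1/\eps)$, where $a>0$ is an absolute constant.
\end{theorem}

So, if $\mathrm P\ne\mathrm{NP}$, then for fixed $d\ge4$ and fixed $c\ge 1$ a constant ratio is achievable \emph{exactly when $c>1$}. The case $c=1$ remains open in dimensions two and three.

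\subsection{Related Work}

Computing a sparsest or a lightest spanner exactly is NP-hard~\cite{KK,CC}. The pruning approach of~\cite{LST} has been extended to light spanners of planar graphs, again with an exponential log-star loss~\cite{LSTp}. For unweighted unit disk graphs there is an approximation scheme for stretch at least $4$~\cite{DMS}.

Constant-factor approximations were recently ruled out for several geometric covering problems, including hitting halfspaces in $\R^6$~\cite{EGR} and covering points by lines~\cite{lines}. We need a covering problem that fits into a spanner instance in $\R^4$, and we prove its hardness directly.

\section{Technical Overview}

\paragraph{Long edges.} The log-star in~\cite{LST} comes from pairs that force the optimum to buy a long edge. Choosing these edges is a covering problem, which~\cite{LST} solves by repeated greedy rounds, each of which increases the stretch. We solve it in one step. The edges useful to a pair form a product $P\times Q$ of two sets, each with its own radius. We first discard the products that meet a smaller one, as in priority $k$-center~\cite{Ple}. The others can only cross, so Dilworth's theorem splits them into few chains, as it does for crossing rectangles (see, e.g.,~\cite{ST}). Radii change geometrically along a chain, and we show that four edges serve a whole chain.

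\paragraph{Short edges.} For the remaining pairs we use two ideas of~\cite{LST}: add \emph{helper edges} greedily, and stitch earlier edges into a path. A covering lemma shows that each helper edge pays with a fresh portion of the optimum. This bounds both costs at once. For blow-up $1+\gamma$, a clique on a fine net replaces the helper edge, and a linear program selects a small part of each product.

\paragraph{Hardness.} We reduce Label Cover to set cover in the manner of Lund and Yannakakis~\cite{LY}. The sets are prefix rectangles, like those of Pach and Tardos~\cite{PT}. Soundness uses Friedgut's ``pedestrian'' argument for increasing trails (see~\cite{Win}). We then place points in $\R^4$ so that the neighbors of each of many source points must form a cover.

\section{Preliminaries}

Throughout, $G$ is an arbitrary $(1+\eps)$-spanner of $X$, and $\pi_{s,t}$ is a fixed shortest $st$-path in $G$. The algorithms do not know $G$, so bounds in terms of $G$ apply to both $E_\spa$ and $E_\light$. The \emph{scale} of a pair $(s,t)$ is the power of two $\Lambda$ with $\|st\|\in[\Lambda,2\Lambda)$. A \emph{polygon} means a polygonal path. An \emph{$r$-net} is a maximal subset with pairwise distances greater than $r$.

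\paragraph{Excess.} For a unit vector $u$ and a vector $z$, let $z^{\perp u}$ be the component of $z$ orthogonal to $u$, and let $\hat z=z/\|z\|$. The \emph{excess} of $z$ is
\[f_u(z)=\|z\|-\ip{z,u}=\tfrac12\|z\|\,\|\hat z-u\|^2 .\]
The excess of a polygon is the sum of the excesses of its segments. An $st$-polygon has length $\ip{t-s,u}$ plus its excess, and a chord has at most the excess of the part that it shortcuts. Since $\|z^{\perp u}\|^2=f_u(z)(\|z\|+\ip{z,u})$, we have
\begin{equation}\label{eq:perp}
\|z^{\perp u}\|^2\le2\|z\|f_u(z),\qquad f_u(z)\le\|z^{\perp u}\|^2/\ip{z,u}\quad\text{if }\ip{z,u}>0 .
\end{equation}
For another unit vector $u'$, the triangle inequality gives
\begin{equation}\label{eq:turn}
\|z^{\perp u'}\|\le\|z^{\perp u}\|+\|z\|\|u-u'\|,\qquad f_{u'}(z)\le2f_u(z)+\|z\|\|u-u'\|^2 .
\end{equation}

\paragraph{An anisotropic metric.} For $b>0$, define
\[N(z)=N_{u,b}(z)=\sqrt{\|z\|}+\|z^{\perp u}\|/\sqrt b .\]
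Then $N(x-y)$ is a metric. By~\eqref{eq:perp}, $f_u(z)=O(b)$ implies $N(z)=O(\sqrt{\|z\|})$. Also $N(\lambda^2z)\le\lambda N(z)$ for $0\le\lambda\le1$. Comparing volumes gives the \emph{packing bound}: an $N$-ball of radius $R$ contains at most $O(R/r)^{2d}$ points at pairwise $N$-distance greater than $r$, for $r\le R$.

\begin{lemma}[Perturbation]\label{lem:pert}
If $f_u(z)=O(b)$ and $N(h)\le\lambda\sqrt{\|z\|}$ with $\lambda\le1/2$, then $f_u(z+h)\le f_u(z)+O(\lambda b)$.
\end{lemma}
\begin{proof}
We have $\|h\|\le\lambda^2\|z\|$ and $\|h^{\perp u}\|\le\lambda\sqrt{b\|z\|}$. Moreover $\phi:=\|\hat z-u\|=O(\sqrt{b/\|z\|})$, so~\eqref{eq:turn} gives $\|h^{\perp\hat z}\|=O(\lambda\sqrt{b\|z\|})$. Applying~\eqref{eq:perp} with direction $\hat z$ yields $f_{\hat z}(z+h)=O(\lambda^2b)$. Hence
\[f_u(z+h)-f_u(z)=f_{\hat z}(z+h)+\ip{\hat z-u,h}\le O(\lambda^2b)+\phi\|h^{\perp u}\|+\tfrac12\phi^2\|h\|=O(\lambda b).\qedhere\]
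\end{proof}

\begin{lemma}[Stitching]\label{lem:stitch}
Let $s,t\in X$. Suppose an $st$-polygon has length $\ell$, and its segments that are not edges of $H$ have total length $R$. If $H$ has stretch at most $1+\eps'$ for all pairs at distance at most $R$, then $\dist_H(s,t)\le\ell+\eps'R$.
\end{lemma}
\begin{proof}
Each maximal run of segments outside $H$ joins two points of $X$ at distance at most $R$. Replace it by a shortest path in $H$.
\end{proof}

For charging, we regard $G$ as the disjoint union of its open edges, with length measure $\len$. Thus two paths share a point only if they share the edge containing it.

\begin{lemma}[Charging]\label{lem:charge}
Let $F_j\subseteq\pi_{s_j,t_j}$, $j=1,\dots,J$, be pairwise disjoint sets with $\len(F_j)\ge\theta\|s_jt_j\|$. Then $\sum_j\|s_jt_j\|\le\|G\|/\theta$ and $J\le2|G|/\theta$.
\end{lemma}
\begin{proof}
The first bound is immediate. For the second, spread a unit mass uniformly over each edge of $G$. Edges of $\pi_{s_j,t_j}$ have length at most $2\|s_jt_j\|$, so $F_j$ has mass at least $\theta/2$.
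\end{proof}

\paragraph{Boxes.} A \emph{box} $D$ consists of nonempty sets $P_D,Q_D\subseteq X$ and radii $r_D,r'_D$ that are powers of two. Two boxes \emph{meet} if their products $P\times Q$ intersect. A box $D$ \emph{dominates} $D'$ if they meet, $r_D\le r_{D'}$ and $r'_D\le r'_{D'}$.

\begin{lemma}[Grouping]\label{lem:group}
Consider a family of boxes in which at most $\nu$ boxes are pairwise non-meeting. In polynomial time it can be partitioned into at most $\nu$ groups, each with a \emph{spine} $D_1,\dots,D_l$ of boxes from the family, such that:
\begin{enumerate}
\item consecutive spine boxes meet, $r$ strictly increases along the spine, and $r'$ strictly decreases;
\item every member of the group is dominated by a spine box.
\end{enumerate}
Choose \emph{anchors} $x_0\in P_{D_1}$ and $y_0\in Q_{D_l}$. Suppose that in some metric $\operatorname{diam}P_D\le\theta r_D$ for all boxes of the group and its spine. Then, for every member $D$, the anchor $x_0$ is within $3\theta r_D$ of each point of $P_D$. The same holds for $y_0$, $Q_D$ and $r'_D$.
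\end{lemma}
\begin{proof}
Scan the boxes by nondecreasing $r_Dr'_D$, and keep a box unless a box kept earlier dominates it. If two kept boxes meet, the later one is strictly smaller in one radius, and hence strictly larger in the other. Direct such pairs towards the larger $r$.

Reachability is a partial order whose antichains are pairwise non-meeting. By Dilworth's theorem, the kept boxes split into at most $\nu$ chains, which a maximum bipartite matching finds. A group consists of a chain and the boxes discarded on account of its members. Its spine is a directed path through the chain. Finally, if $D_k$ dominates $D$, then the distance in question is at most $\theta(r_{D_1}+\dots+r_{D_k})+\theta r_D\le3\theta r_D$.
\end{proof}

\section{Instance Optimality with Absolute Constants}\label{sec:abs}

\subsection{A Two-Phase Algorithm}

We fix absolute constants in the following order: a small $\delta\le1/10$, a large $K$, then $c=500(K+10)$, and finally a small $\eps_0$. No $O(\cdot)$ term in this section depends on $K$ or $c$. For a pair $(s,t)$, write $L=\|st\|$ and
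\[\Gamma(s,t)=\{x\in X:\|sx\|+\|xt\|\le(1+\eps)L\}.\]
The \emph{depth} of $x$ is $\ip{x-s,t-s}/L$. The pair is \emph{hollow} if every point of $\Gamma(s,t)$ is within $\delta L$ of $s$ or of $t$.

\begin{lemma}\label{lem:bridge}
One can compute a set $B$ with $|B|=O(|G|)$ and $\|B\|=O(\|G\|)$ that contains a \emph{bridge} for every hollow pair $(s,t)$: an edge $xy$ with $\|sx\|,\|yt\|\le L/8$ and $\|sx\|+\|xy\|+\|yt\|\le(1+O(\eps))L$.
\end{lemma}

\paragraph{First phase.} Set $H\leftarrow B$.

\paragraph{Second phase.} Scan all pairs by nondecreasing length. Call $(s,t)$ \emph{violated} if $\dist_H(s,t)>(1+c\eps)L$ when it is scanned. In that case, among the points $a\in X$ of depth in $[0.35L,0.4L]$ and $a'\in X$ of depth in $[0.6L,0.65L]$, choose two that minimize $\|sa\|+\|aa'\|+\|a't\|$. Add the \emph{helper edge} $aa'$ to $H$.

\subsection{Construction of the Bridges}

\begin{proof}[Proof of Lemma~\ref{lem:bridge}]
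Fix a scale $\Lambda$ and put $b=\eps\Lambda$. The constants in this proof do not depend on $\delta$.

Each hollow pair $(s,t)$ of scale $\Lambda$ defines a box $D$. Let $P_D$ and $Q_D$ be the parts of $\Gamma(s,t)$ near $s$ and near $t$. Let $p\in P_D$ be farthest from $s$, and let $r_D$ be the least power of two with $r_D^2\ge\max\{\|sp\|,b\}$. Define $r'_D$ symmetrically. Both radii are $O(\sqrt{\delta\Lambda})$.

The vertices of $\pi_{s,t}$ lie in $P_D\cup Q_D$, so this path has an edge from $P_D$ to $Q_D$. That edge belongs to the set $G_\Lambda$ of edges of $G$ with length in $[\Lambda/2,3\Lambda]$. Non-meeting boxes use different directed edges, so Lemma~\ref{lem:group} produces at most $2|G_\Lambda|$ groups. Each edge of $G$ lies in at most three sets $G_\Lambda$, and bridges have length at most $3\Lambda$. It therefore suffices to serve each group with four bridges.

\emph{A common direction.} Let $u_D$ be the direction of $t-s$, and let $(x,y)\in P_D\times Q_D$. The component of $y-x$ along $u_D$ is at least $\Lambda/2$. By~\eqref{eq:perp}, its orthogonal component has length at most $2(r_D+r'_D)\sqrt b$. So the direction of $y-x$ is within $O((r_D+r'_D)\sqrt b/\Lambda)$ of $u_D$. Meeting boxes share such a pair $(x,y)$, and both radii form geometric sums along a spine. Hence all directions in a group and its spine are within $O(\sqrt\eps)$ of one unit vector $u$.

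Put $N=N_{u,b}$. By~\eqref{eq:turn}, every $x\in P_D$ has $f_u(x-s)=O(b)$, and so $N(x-s)=O(r_D)$. By Lemma~\ref{lem:group}, the anchor satisfies $N(x_0-s)=O(r_D)$ for every member $D$ of the group.

\emph{Two points on each side.} We claim that there is $x_1\in X$ such that every member has an $x\in\{x_0,x_1\}$ with
\begin{equation}\label{eq:serve}
f_u(x-s)=O(b),\qquad N(x-s)=O(\sqrt{\delta\Lambda}).
\end{equation}
Write $r=r_D$, and note that $\ip{p-s,u}\ge r^2/4-O(b)$. If $\ip{p-s,u}<r^2/8$, then $r^2=O(b)$, and $x_0$ works because $f_u(x_0-s)\le2\|sx_0\|=O(r^2)$. If $\ip{x_0-s,u}\ge r^2/16$, then $x_0$ works by~\eqref{eq:perp}. Every remaining member satisfies
\[\ip{p-s,u}\ge r^2/8\qquad\text{and}\qquad\ip{p-x_0,u}\ge r^2/16 .\]
Among the points $p$ of the remaining members, let $x_1$ maximize $\ip{p,u}$, and let $r_*$ be the corresponding radius. For any remaining member, $h=\ip{x_1-s,u}$ satisfies both
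\[h\ge r^2/8\qquad\text{and}\qquad h=\ip{x_1-x_0,u}+\ip{x_0-s,u}\ge r_*^2/16-O(r^2).\]
Thus $N(x_1-s)=O(r_*+r)=O(\sqrt h)$, and~\eqref{eq:perp} gives $f_u(x_1-s)=O(b)$. This proves the claim.

Define $y_1$ symmetrically. Each member now has an edge $xy\in\{x_0,x_1\}\times\{y_0,y_1\}$ satisfying~\eqref{eq:serve} and its mirror image. For $\delta$ small enough, $\|sx\|,\|yt\|\le L/8$. Then $\ip{y-x,u}\ge L/2$ and $\|(y-x)^{\perp u}\|=O(\sqrt{b\Lambda})$, so $f_u(y-x)=O(b)$. The polygon $s,x,y,t$ has excess $O(b)$, and hence $xy$ is a bridge.
\end{proof}

\subsection{Stretch Analysis}

We show by induction that each pair has stretch at most $1+c\eps$ once it has been scanned. Consider the moment when $(s,t)$ is scanned. Call an $st$-polygon \emph{good} if its length is at most $(1+K\eps)L$ and it contains edges of $H$ of total length at least $L/400$. Its other segments then have total length at most $(1-1/500)L$. By Lemma~\ref{lem:stitch}, a good polygon implies
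\begin{equation}\label{eq:good}
\dist_H(s,t)\le(1+K\eps)L+c\eps(1-1/500)L\le(1+c\eps)L .
\end{equation}

\begin{lemma}\label{lem:helper}
If $(s,t)$ is violated, then its helper edge exists and $\|sa\|+\|aa'\|+\|a't\|\le(1+O(\eps))L$.
\end{lemma}
\begin{proof}
Start with the polygon $st$ and refine it in rounds. In each round, split every non-hollow segment $xy$ longer than $L/25$ at a point of $\Gamma(x,y)$ farther than $\delta\|xy\|$ from both ends. Both pieces have length at most $(1+\eps-\delta)\|xy\|\le(1-\delta/2)\|xy\|$. So the process stops after $O(1/\delta)$ rounds, with a polygon of length $(1+O(\eps))L$.

If a segment longer than $L/25$ remains, it is hollow. Routing it through its bridge gives a good polygon, contradicting~\eqref{eq:good}. So all segments have length at most $0.04L$. The first vertices of depth at least $0.355L$ and at least $0.605L$ are then valid choices for $a$ and $a'$.
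\end{proof}

After $aa'$ is added, the polygon $s,a,a',t$ is good. This completes the induction.

\subsection{Sparsity and Lightness Analysis}

List the violated pairs in scanning order as $(s_j,t_j)$, with lengths $L_j$, directions $u_j$ and paths $\pi_j=\pi_{s_j,t_j}$. Let $A_j$ be the set of points of $\pi_j$ that have arc-length position in $[0.45L_j,0.55L_j]$ and lie on an edge with direction within $10\sqrt\eps$ of $u_j$. Edges with other directions have excess above $50\eps$ per unit length, while $\pi_j$ has excess at most $\eps L_j$. Hence $\len(A_j)\ge0.08L_j$.

\begin{lemma}\label{lem:fresh}
$\len\big(A_j\setminus\bigcup_{i<j}A_i\big)\ge0.04L_j$.
\end{lemma}
\begin{proof}
Suppose not, and put $u=u_j$. Then the set $Z=A_j\cap\bigcup_{i<j}A_i$ has length at least $0.04L_j$. For $p\in Z$, choose $i=i(p)<j$ with $p\in A_i$. Let $I_p$ be the arc of $\pi_j$ extending $0.3L_i$ to each side of $p$; it exists because $L_i\le L_j$. Let $q,q'$ be its endpoints and $E_p$ its excess.

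We reroute $I_p$ through the helper edge $aa'$ of pair $i$. Both paths use the edge containing $p$, so $u$ is within $20\sqrt\eps$ of $\pm u_i$. With respect to pair $i$, the point $p$ has depth in $[0.44L_i,0.55L_i]$. By~\eqref{eq:perp} and Lemma~\ref{lem:helper}, the points $p,a,a'$ lie within $O(\sqrt\eps L_i)$ of the line $s_it_i$. After swapping $a$ and $a'$ if necessary, we get
\[\|pa\|,\|pa'\|\le0.22L_i,\quad\ip{a'-a,u}\ge0.19L_i,\quad\|(a-p)^{\perp u}\|,\|(a'-p)^{\perp u}\|=O(\sqrt\eps L_i).\]

We claim that the polygon $q,a,a',q'$ has excess $O(\eps L_i+E_p)$. This is trivial if $E_p\ge0.01L_i$. Otherwise $\ip{p-q,u}\ge0.29L_i$, and so $\ip{a-q,u}\ge0.07L_i$. Also $\|(a-q)^{\perp u}\|=O(\sqrt{L_iE_p}+\sqrt\eps L_i)$. Now~\eqref{eq:perp} bounds the excess of $qa$ as claimed. The segment $a'q'$ is symmetric, and $aa'$ has excess $O(\eps L_i)$ by~\eqref{eq:perp}.

By Vitali's covering lemma, there are disjoint arcs $I_p$ whose five-fold enlargements cover $Z$. For these arcs, $0.04L_j/3\le\sum L_{i(p)}\le2L_j$ and $\sum E_p\le\eps L_j$. Reroute all of them. The resulting polygon has excess $O(\eps L_j)$, and its helper edges have total length at least $0.2\sum L_{i(p)}\ge L_j/400$. It is therefore good, which is impossible since pair $j$ was violated.
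\end{proof}

\paragraph{Putting it all together.} The sets in Lemma~\ref{lem:fresh} are pairwise disjoint, and the $j$th helper edge is shorter than $L_j$. By Lemma~\ref{lem:charge}, there are at most $50|G|$ helper edges, of total length at most $25\|G\|$. With Lemma~\ref{lem:bridge}, this proves the first assertion of Theorem~\ref{thm:abs}.

\section{Fast Implementation}

We now prove the second assertion of Theorem~\ref{thm:abs}. Write $\Upsilon$ for any factor $(d/\eps)^{O(d)}$. In $\Upsilon n\log n$ time one can build a $(1+\eps)$-spanner $G_0$ with $\Upsilon n$ edges, and a compressed quadtree that returns a fixed representative of any nonempty grid cell in $\Upsilon\log n$ time~\cite[Chapters 2 and 3]{HP}. At scale $\Lambda$ we use cells of diameter in $(\eps\Lambda/2,\eps\Lambda]$. Let $X_\Lambda$ be their set of representatives.

\paragraph{Demands.} Among edges of $G_0$ that have the same scale and join the same two cells, keep only one. Call the kept edges \emph{demands}. They form a $(1+8\eps)$-spanner: by induction on distance, an edge $xy\in G_0$ can be routed through its kept copy with length at most $(1+6\eps)\|xy\|$. Any ball of radius $O(\Lambda\log(1/\eps))$ meets at most $\Upsilon$ demands of scale $\Lambda$. We process only demands, going through the scales in increasing order and running both phases at each scale.

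\paragraph{First phase.} Redefine $\Gamma(s,t)$ to consist of $s$, $t$ and all $x\in X_\Lambda$ with $\|sx\|+\|xt\|\le(1+3\eps)L$. This set can be listed in $\Upsilon\log n$ time, and it contains the representatives of all vertices of $\pi_{s,t}$. For a hollow demand, some directed edge of $G_\Lambda$ therefore has its representatives in $P_D\times Q_D$. So $\nu\le2|G_\Lambda|$ still holds, and only constants change in the proof of Lemma~\ref{lem:bridge}.

Spines have at most $l=O(\log(1/\eps))$ boxes, so each box meets or is comparable to at most $\Upsilon$ others. If $n'$ boxes are kept, then $\nu\ge n'/l$. After $l$ phases, the Hopcroft--Karp algorithm~\cite{HK} has a matching within $n'/l$ of the maximum. This gives at most $2\nu$ chains in $\Upsilon n'$ time.

\paragraph{Second phase.} We search for helper endpoints among the points of $X_\Lambda$ within $2L$ of $s$. In the proof of Lemma~\ref{lem:helper}, replace the two pieces of each split by their paths of demands. The new segments still have length at most $(1-\delta/2)\|xy\|$. At the end, move $a,a'$ to their representatives. This adds $O(\eps L)$ to the length and keeps the depths in range.

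To test a demand of scale $\Lambda$, run Dijkstra's algorithm from $s$ up to distance $3\Lambda$, with all edges of $H$ shorter than $\eps\Lambda/n$ contracted, much as in~\cite{LST}. This underestimates $\dist_H(s,t)$ by at most $\eps\Lambda$. We add a helper edge if the estimate exceeds $(1+c\eps)L$, in which case the demand is indeed violated. Scanned demands have stretch at most $1+(c+1)\eps$. Hence all pairs at distance at most $(1-1/500)L$ have stretch at most $1+(c+10)\eps$. Our choice of $c$ leaves room for this in~\eqref{eq:good}, so the analysis of Section~\ref{sec:abs} applies. The output has stretch at most $1+(c+10)\eps$.

\paragraph{Running time.} The graph $H$ has at most $\Upsilon n$ edges. Each of them survives $O(\log(n/\eps))$ scales before it is contracted. At each scale it is scanned by at most $\Upsilon$ searches, and each scan costs $O(\log n)$ for heap and union--find operations. The total time is $\Upsilon n\log^2n$.

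\section{Instance Optimality with Arbitrarily Small Slack}

We prove Theorem~\ref{thm:gamma} with stretch $1+\eps'$, where $\eps'=(1+C\gamma)\eps$. Here $C$ is a large absolute constant and $\gamma\le1/C$ is a power of two; rescaling $\gamma$ gives the stated form. No $O(\cdot)$ term below depends on $C$. If $\eps>\gamma^4$, the greedy $(1+\gamma^4)$-spanner suffices by the bounds quoted in the introduction. So assume $\eps\le\gamma^4$.

\subsection{A Tube-Activation Algorithm}

For each scale $\Lambda$, put $b=\eps\Lambda$ and take a $\sqrt\eps$-net of the directions of the pairs of that scale. For each direction $u$ in this net, take a $\sqrt\Lambda$-net of $X$ in the metric $N=N_{u,b}$. Each point $o$ of the latter net defines a \emph{tube} $T=(\Lambda,u,o)$. Assign every pair $(s,t)$ to a tube of its scale such that its direction is within $\sqrt\eps$ of $u$ and $N(s-o)\le\sqrt\Lambda$. Then $f_u(t-s)\le b$, the path $\pi_{s,t}$ has excess at most $3b$, and every point $x$ on it has $N(x-o)=O(\sqrt\Lambda)$.

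The \emph{portals} of $T$ form a $\gamma^3\sqrt\Lambda$-net, in the metric $N$, of $\{x\in X:N(x-o)\le\sqrt\Lambda/\gamma\}$. There are $\gamma^{-O(d)}$ portals, at pairwise Euclidean distance $O(\Lambda/\gamma^2)$.

Let $G_T$ be the set of edges of length at least $\gamma^3\Lambda$ on the paths $\pi_{s,t}$ of the pairs assigned to $T$. An edge $e$ belongs to at most $\gamma^{-O(d)}$ sets $G_T$. Indeed, there are $O(\log(1/\gamma))$ choices for $\Lambda$, the vector $u$ is within $O(\sqrt{\eps/\gamma^3})$ of a direction of $e$, and $o$ is within $N$-distance $O(\sqrt\Lambda)$ of an endpoint of $e$.

\begin{lemma}\label{lem:tube}
For each tube $T$, one can compute a set $B_T$ of $\gamma^{-O(d)}(1+|G_T|)$ edges of length $O(\Lambda)$ with the following property. Every pair $(s,t)$ assigned to $T$ has a polygon of length at most $(1+\eps)\|st\|+O(\gamma b)$ whose segments outside $B_T$ have total length $O(\gamma\Lambda)$.
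\end{lemma}

The algorithm starts with $H=\emptyset$ and scans the pairs by nondecreasing length. If $\dist_H(s,t)>(1+\eps')\|st\|$, it \emph{activates} the tube $T$ of the pair: it adds $B_T$ and all edges between portals of $T$. By induction and Lemmas~\ref{lem:stitch} and~\ref{lem:tube}, this pair and every later pair of $T$ then satisfy
\begin{equation}\label{eq:fine}
\dist_H(s,t)\le(1+\eps)\|st\|+O(\gamma b)+2\eps\cdot O(\gamma\Lambda)\le(1+\eps')\|st\|.
\end{equation}
So $H$ is a $(1+\eps')$-spanner, and no tube is activated twice.

\subsection{Serving a Tube}

Fix $T=(\Lambda,u,o)$. A \emph{request} is a tuple $(s,\alpha,t,\alpha')$ with $s,t\in X$ and \emph{thresholds} $\alpha,\alpha'\in\{0,\gamma b,2\gamma b,\dots,4b\}$. Its \emph{options} are the ordered pairs in $P\times Q$, where
\begin{align*}
P&=\{x\in X:\|sx\|\le3\gamma^3\Lambda,\ f_u(x-s)\le\alpha\},\\
Q&=\{y\in X:\|yt\|\le3\gamma^3\Lambda,\ f_u(t-y)\le\alpha'\}.
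\end{align*}

\begin{lemma}[Rounding]\label{lem:round}
Suppose we are given nonnegative weights of total $W$ on $X\times X$, and a set of requests, each with options of total weight at least $1$. Then one can compute $\gamma^{-O(d)}W$ pairs such that each request has a pair $(x,y)$ among them with
\[f_u(x-s)\le\alpha+O(\gamma b),\quad f_u(t-y)\le\alpha'+O(\gamma b),\quad N(x-s),N(t-y)=O(\gamma^{3/2}\sqrt\Lambda).\]
\end{lemma}
\begin{proof}
Treat each of the $O(\gamma^{-2})$ values of $(\alpha,\alpha')$ separately. For a request, let $p\in P$ be farthest from $s$, and let $r$ be the least power of two with $r^2\ge\max\{\|sp\|,b\}$. Then $r=O(\gamma^{3/2}\sqrt\Lambda)$, and $P$ lies within $N$-distance $O(r)$ of $s$. Partition $P$ into $\gamma^{-O(d)}$ cells of $N$-diameter at most $\gamma^2r$. Do the same for $Q$, with its radius $r'$.

The heaviest product $P'\times Q'$ of two cells has weight at least $\gamma^{O(d)}$. Apply Lemma~\ref{lem:group} to the boxes $(P',Q',r,r')$. There are at most $\gamma^{-O(d)}W$ groups. By symmetry, it suffices to find two points per group that serve the $s$-side of all its requests.

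For a request in the group, take $x\in P'$. The anchor satisfies $N(x_0-x)\le3\gamma^2r$. If $\|sx\|\ge\gamma^2r^2$, then $x_0$ works by Lemma~\ref{lem:pert} with $\lambda=3\gamma$. Otherwise $N(x_0-s)=O(\gamma r)$. If in addition $\|sp\|<b$, then $\|sx_0\|=O(\gamma^2b)$, and $x_0$ works again.

Among the remaining requests, take one with the largest radius, and denote its data by $s_*,p_*,r_*$. Every remaining request has $N(s_*-s)=O(\gamma r_*)=O(\gamma\sqrt{\|s_*p_*\|})$. By Lemma~\ref{lem:pert}, $f_u(p_*-s)\le\alpha+O(\gamma b)$. Also $N(p_*-s)=O(r_*)$. So $p_*$ works for all of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
We use the following case of Lemma~\ref{lem:pert}, with $\lambda=O(\gamma)$.
\begin{quote}
$(*)$ Let $\|vv'\|\ge\gamma\Lambda$ and $N(x-v),N(y-v')=O(\gamma^{3/2}\sqrt\Lambda)$. If one of $f_u(v'-v)$ and $f_u(y-x)$ is $O(b)$, then they differ by $O(\gamma b)$.
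\end{quote}

A \emph{plan} for a pair $(s,t)$ of $T$ consists of thresholds $\alpha,\alpha'$ and a polygon, which is either $s,t$ or $s,w,t$ for a portal $w$. The length of the polygon plus $\alpha+\alpha'$ must be at most $(1+\eps)\|st\|+C_0\gamma b$, where $C_0$ is a suitable absolute constant. A plan of the first kind makes the request $(s,\alpha,t,\alpha')$. A plan of the second kind makes the request $(s,\alpha,w,0)$ if $\|sw\|\ge\gamma\Lambda$, and the request $(w,0,t,\alpha')$ if $\|wt\|\ge\gamma\Lambda$.

Let $G^+$ consist of $G_T$ and all edges that join a portal to a portal or to an endpoint of an edge of $G_T$. Then $|G^+|\le\gamma^{-O(d)}(1+|G_T|)$. We claim that \emph{every pair of $T$ has a plan each of whose requests has an option in $G^+$}.

Let $x$ be the last vertex of $\pi_{s,t}$ within arc length $2\gamma^3\Lambda$ of $s$. Let $y$ be the first vertex within that arc length of $t$. If $x$ and $y$ are consecutive, then $xy\in G_T$. Round $f_u(x-s)$ and $f_u(t-y)$ up to thresholds $\alpha$ and $\alpha'$. By $(*)$, this gives a plan of the first kind with option $(x,y)$.

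Otherwise, let $w_0$ be a vertex between $x$ and $y$, and let $w$ be its nearest portal in the metric $N$. Modify the polygon $s,x,w_0,y,t$ as follows.
\begin{itemize}
\item If $\|sw\|<\gamma\Lambda$, delete $x$. Otherwise keep $x$ if the edge of $\pi_{s,t}$ leaving $x$ is in $G_T$. If it is not, then $x$ has arc-length position above $\gamma^3\Lambda$, and we move $x$ to its nearest portal.
\item Treat $y$ symmetrically, and move $w_0$ to $w$.
\end{itemize}
A chord of $\pi_{s,t}$ is shorter than its arc by at most $3b$. Hence every segment with a moved endpoint had length at least $\gamma^3\Lambda/2$, and by Lemma~\ref{lem:pert} its excess grows by $O(\gamma b)$. Round the new values of $f_u(x-s)$ and $f_u(t-y)$ up to thresholds $\alpha$ and $\alpha'$, using $0$ for a deleted point. If $x$ is present, then $(*)$ gives $\|sw\|+\alpha\le\|sx\|+\|xw\|+O(\gamma b)$, and $(x,w)$ is an option in $G^+$. The same holds for $y$. We obtain a plan of the second kind, proving the claim.

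Now solve the following linear program, with nonnegative variables $\omega_{xy}$ for ordered pairs and $\theta_\Pi$ for plans. Minimize $\sum\omega_{xy}$ subject to two families of constraints. For each pair of $T$, the variables of its plans sum to at least $1$. For each request of a plan $\Pi$, its options have total $\omega$-weight at least $\theta_\Pi$. By the claim, the optimum is at most $2|G^+|$.

Each pair has at most $\gamma^{-O(d)}$ plans. Select one with the largest $\theta_\Pi$, multiply $\omega$ by $\gamma^{-O(d)}$, and apply Lemma~\ref{lem:round} to the requests of the selected plans. Let $B_T$ consist of the resulting edges that some request uses. In each selected polygon, replace every requested segment $vv'$ by the corresponding polygon $v,x,y,v'$. By $(*)$, the total length grows by at most $\alpha+\alpha'+O(\gamma b)$. The segments outside $B_T$ have total length $O(\gamma\Lambda)$.
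\end{proof}

\subsection{Sparsity and Lightness Analysis}

An activation adds $\gamma^{-O(d)}(1+|G_T|)$ edges of length $O(\Lambda/\gamma^2)$. If $G_T\ne\emptyset$, we charge them to the edges of $G_T$. These have length at least $\gamma^3\Lambda$, and each lies in $\gamma^{-O(d)}$ such sets. So these activations add $\gamma^{-O(d)}|G|$ edges, of total length $\gamma^{-O(d)}\|G\|$.

List the activated tubes with $G_T=\emptyset$, in order, as $T_j=(\Lambda_j,u_j,o_j)$. Let $\pi_j$ be the path of the pair that activated $T_j$. All its edges are shorter than $\gamma^3\Lambda_j$. Let $A_j$ be the union of those edges of $\pi_j$ whose direction is within $\sqrt{\eps/\gamma}$ of $u_j$. As $\pi_j$ has excess at most $3\eps\Lambda_j$, its other edges have total length at most $6\gamma\Lambda_j$.

\begin{lemma}\label{lem:fresh2}
$\len\big(A_j\setminus\bigcup_{i<j}A_i\big)\ge\gamma\Lambda_j$.
\end{lemma}
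\begin{proof}
Suppose not, and put $\Lambda=\Lambda_j$ and $u=u_j$. Then $Z=A_j\cap\bigcup_{i<j}A_i$ covers all of $\pi_j$ except for length $O(\gamma\Lambda)$.

\emph{Choosing intervals.} Parametrize $\pi_j$ by arc length. For $p\in Z$, choose $i<j$ with $p\in A_i$, and assign to $p$ the half-open dyadic interval of length $\gamma\Lambda_i$ that contains it. The maximal assigned intervals are disjoint and cover $Z$. Consider such an interval $I$, assigned to a point $p\in A_i$. By maximality, every point of $Z\cap I$ lies on an edge shorter than $\gamma^3\Lambda_i=\gamma^2|I|$.

Discard $I$ if it extends past the end of $\pi_j$, if its excess is above $\eps\Lambda_i=(\eps/\gamma)|I|$, or if $\len(Z\cap I)<3\gamma|I|$. Each of the three rules loses $O(\gamma\Lambda)$ of $Z$ in total.

In a remaining interval, trim $\gamma|I|$ from both ends and take the extreme points of the closure of what is left of $Z$. Choose vertices $x,y$ of $\pi_j$ within arc length $\gamma^2|I|$ of these two points. They cut $I$ into three arcs of length at least $\gamma|I|/2$. The middle arc contains all of $Z\cap I$ except for length $4\gamma|I|$. Each of the three chords has length at least $\gamma^2\Lambda_i/4$ and excess at most $\eps\Lambda_i$.

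\emph{Moving to portals.} Since $p\in A_i\cap A_j$, the vector $u$ is within $2\sqrt{\eps/\gamma}$ of $\pm u_i$. By~\eqref{eq:turn}, the functions $N'=N_{u,\eps\Lambda_i}$ and $N_i=N_{u_i,\eps\Lambda_i}$ agree up to a factor of $3$ on vectors of length at most $|I|$. Therefore
\[N_i(x-o_i)\le3N'(x-p)+N_i(p-o_i)=O(\sqrt{\Lambda_i}).\]
So $T_i$ has a portal within $N'$-distance $3\gamma^3\sqrt{\Lambda_i}$ of $x$, and likewise for $y$. Replace the three arcs by their chords, and move $x,y$ to these portals. The middle chord becomes an edge of $H$. By Lemma~\ref{lem:pert} for $N'$ with $\lambda=O(\gamma^2)$, the length grows by $O(\gamma^2\eps\Lambda_i)=O(\gamma\eps|I|)$.

Do this in every remaining interval. The resulting polygon is longer than $\pi_j$ by at most $O(\gamma\eps\Lambda)$. The middle arcs covered all but $O(\gamma\Lambda)$ of $\pi_j$, and their endpoints moved by at most $\gamma^5|I|$ each. So the segments outside $H$ have total length $O(\gamma\Lambda)$. Thus~\eqref{eq:fine} held before $T_j$ was activated, a contradiction.
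\end{proof}

\paragraph{Putting it all together.} By Lemmas~\ref{lem:fresh2} and~\ref{lem:charge}, there are $O(|G|/\gamma)$ tubes $T_j$, and $\sum_j\Lambda_j=O(\|G\|/\gamma)$. Their activations also add $\gamma^{-O(d)}|G|$ edges, of total length $\gamma^{-O(d)}\|G\|$. All nets are chosen greedily from sets of size at most $n^2$, and each pair has $O(n/\gamma^2)$ plans. The running time is therefore $\mathrm{poly}(n,d,1/\gamma)$, and Theorem~\ref{thm:gamma} follows.

\section{Lower Bounds for Exact Stretch}

\subsection{Covering by Prefix Rectangles}

In \textsc{Prefix Cover}, we are given \emph{elements} $(W,W')$, which are pairs of binary words of length $h$, and \emph{rectangles} $(\psi,\psi')$, which are pairs of binary words of length at most $h$. The rectangle covers the element if $\psi$ is a prefix of $W$ and $\psi'$ is a prefix of $W'$. Let $\opt$ be the least number of given rectangles that cover all elements.

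A \textsc{Label Cover} instance is a biregular bipartite graph on $U\cup V$ with a nonempty relation $R_{uv}\subseteq[m]^2$ for each edge $uv$. Its value is the largest fraction of relations satisfied by a labeling $U\cup V\to[m]$. We use the following consequence of the PCP and parallel repetition theorems~\cite{ALM,Raz,Fei}. For every $k$, a 3SAT formula of size $n_0$ can be converted in $n_0^{O(k)}$ time into an instance with $m=2^{O(k)}$, whose value is $1$ if the formula is satisfiable and at most $2^{-\Omega(k)}$ otherwise. Duplicating vertices preserves the value, so we may assume $|U|=|V|=n_1$.

\begin{lemma}\label{lem:prefix}
Put $h=2m+\lceil\log_2n_1\rceil$ and $S=2n_14^m$. In $2^{O(h)}$ time one can construct a feasible \textsc{Prefix Cover} instance such that value $1$ implies $\opt\le S$, and $\opt\le gS$ implies value at least $1/(32g^2)$.
\end{lemma}
\begin{proof}
Write vertices in binary, and let $\bar x$ denote the reversal of a word $x$. For an edge $uv$ and words $x,x',y,y'\in\{0,1\}^m$, create the element
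\[(\bar y\,u\,x',\ \ \bar x\,v\,y')\]
provided that every $(i,j)\in R_{uv}$ has $x_i\ne x'_i$ or $y_j\ne y'_j$. The rectangles are all pairs of the forms
\[(\bar y\,u\,x'_1\cdots x'_j,\ \ x_m\cdots x_j)\ \text{ with }x_j\ne x'_j,\qquad
(y_m\cdots y_j,\ \ \bar x\,v\,y'_1\cdots y'_j)\ \text{ with }y_j\ne y'_j .\]
The instance is feasible since the relations are nonempty.

Take a copy of the cube $\{0,1\}^m$ for each $(u,y)$ and each $(v,x)$. View a rectangle of the first form as the directed edge of cube $(u,y)$ that flips bit $j$ of $x'_1\cdots x'_{j-1}x_j\cdots x_m$. The second form gives directed edges of the cubes $(v,x)$ in the same way. An element is then covered precisely by the edges of two paths that flip bits in increasing order: the path from $x$ to $x'$ in cube $(u,y)$, and the path from $y$ to $y'$ in cube $(v,x)$.

Given a labeling that satisfies all relations, take in each cube the $2^m$ directed edges that flip the bit labeling its vertex. These $S$ rectangles cover every element.

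Conversely, let $Z$ be a cover with $|Z|\le gS$. Call an undirected cube edge \emph{blocked} if either orientation is in $Z$. Place a walker on every vertex of every cube. In step $j=1,\dots,m$, each walker crosses its edge in direction $j$ unless that edge is blocked. If it is blocked, the walker stays and records $j$. Every step permutes the walkers, so each blocked edge produces exactly two records.

For $x,y\in\{0,1\}^m$, let $\mathcal L_u$ be the list recorded by the walker that starts at $x$ in cube $(u,y)$. Let $\mathcal L_v$ be the list of the walker that starts at $y$ in cube $(v,x)$. By averaging, we can fix $x,y$ such that
\[\sum_u|\mathcal L_u|+\sum_v|\mathcal L_v|\le2|Z|/4^m\le4gn_1.\]
For every edge $uv$, the set $\mathcal L_u\times\mathcal L_v$ meets $R_{uv}$. Otherwise, as each walker flips exactly the bits outside its list, their final positions $x',y'$ would define an element. The two walks avoid $Z$, so this element would be uncovered.

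By regularity and Markov's inequality, at least half of the edges have $|\mathcal L_u|+|\mathcal L_v|\le8g$. Choosing a random label from each list satisfies each such edge with probability at least $1/(16g^2)$.
\end{proof}

\subsection{Sparsity and Lightness Lower Bounds}

\begin{lemma}\label{lem:embed}
Fix $\beta>0$. Given a feasible \textsc{Prefix Cover} instance with $h\ge2$ and $\opt\ge1$, put $M=10^{2h}$. In $2^{O(h)}$ time one can construct $\eps=2^{-\Theta(h)}$ and $X\subset\mathbb Q^4$ such that:
\begin{enumerate}
\item $X$ has a $(1+\eps)$-spanner whose size and weight are $O(M\cdot\opt)$;
\item every $(1+\eps+\eps^{1+\beta})$-spanner of $X$ has size and weight $\Omega(M\cdot\opt)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\eta=10^{-h-2}$, $\tau=10^{-4h-5}$, $\sigma=10^{-Ch}$ and $\eps=\sigma^2/2$. The integer $C=C(\beta)$ is so large that $M\sigma$ and $\eps^\beta$ are negligible compared with $\tau$.

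For a binary word $W$, define $\xi(W)=\sum_kW_k10^{-k}\in[0,1/9]$ and the unit vector
\[\varphi(W)=\Big(\frac{1-\xi^2}{1+\xi^2},\ \frac{2\xi}{1+\xi^2}\Big),\qquad\text{where }\xi=\xi(W).\]
For words with values $\xi$ and $\xi_0$, these vectors have squared distance $4(\xi-\xi_0)^2/((1+\xi^2)(1+\xi_0^2))$. If $\psi$ has length $i$, then $|\xi(W)-\xi(\psi)|$ is at most $\frac19 10^{-i}$ when $\psi$ is a prefix of $W$, and at least $\frac89 10^{-i}$ otherwise. Thus, for a rectangle $(\psi,\psi')$ with lengths $i,j$ and an element $(W,W')$, the number
\[\Phi=100^i\big(\xi(W)-\xi(\psi)\big)^2+\tfrac14100^j\|\varphi(W')-\varphi(\psi')\|^2\]
is below $1/4$ if the rectangle covers the element, and above $3/4$ otherwise.

\paragraph{The point set.} For $w>0$ and $\mu\in\R^3$, write $[w,\mu]$ for the point $(w,\sigma w\mu)\in\R^4$. The set $X$ consists of:
\begin{itemize}
\item a \emph{terminal} $[2,(\eta\xi(W),\varphi(W'))]$ for each element;
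\item a \emph{hub} $[w,(\eta\xi(\psi),\rho\varphi(\psi'))]$ for each rectangle, where
\[\rho=\tfrac14\eta^2100^{j-i},\qquad 2/w-1=(1-\rho)^2+\tfrac12\eta^2100^{-i};\]
\item one \emph{relay} $[0.8,(0,-0.4,0)]$;
\item $M$ collinear \emph{sources} $(0,20k\eps,0,0)$, for $k=1,\dots,M$.
\end{itemize}
Every hub has $w\in[0.99,1.01]$ and $\|\mu\|\le0.01$.

For $p=[w_p,\mu_p]$ and $q=[w_q,\mu_q]$, define $\Delta(p,q)=\|\mu_p-\mu_q\|^2+1-w_q/w_p$. For $w\ge0.1$ and $\|v\|=O(1)$, we have $\|(w,\sigma v)\|=w+\eps\|v\|^2/w+O(\eps^2)$. We also have the identity
\[w_p\|\mu_p\|^2+\frac{\|w_q\mu_q-w_p\mu_p\|^2}{w_q-w_p}-w_q\|\mu_q\|^2=\frac{w_pw_q}{w_q-w_p}\|\mu_p-\mu_q\|^2 .\]
Together they show that, for every source $s$ and all non-sources $p,q$ with $w_q-w_p\ge0.1$,
\begin{equation}\label{eq:detour}
\|sp\|+\|pq\|-(1+\eps)\|sq\|=\eps\Big(\frac{w_pw_q}{w_q-w_p}\,\Delta(p,q)+O(M\sigma)\Big).
\end{equation}
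The coefficient of $\Delta$ is at least $0.8$.

Unit vectors satisfy $\|\varphi-\rho\varphi_0\|^2=(1-\rho)^2+\rho\|\varphi-\varphi_0\|^2$. For a hub $p$ and a terminal $q$, this gives $\Delta(p,q)=\eta^2100^{-i}(\Phi-\frac12)$. So $\Delta(p,q)\le-\tau$ if $p$ covers $q$, and $\Delta(p,q)\ge\tau$ otherwise. If $p$ is the relay, then $\Delta(p,q)\le0.41^2+1-0.99/0.8<-0.06$ for every hub $q$, while $\Delta(p,q)\ge1.37^2-1.5>0.3$ for every terminal $q$.

\paragraph{Upper bound.} Take the complete graph on the non-sources, which has at most $(6\cdot4^h)^2\le M$ edges. Add the straight path through the sources. Join each source to the relay and to the hubs of an optimal cover. By~\eqref{eq:detour}, a source reaches every hub through the relay, and every terminal through a covering hub, with stretch at most $1+\eps$. This spanner has at most $M(\opt+3)$ edges, each of length at most $2$.

\paragraph{Lower bound.} Consider a $(1+\eps+\eps^{1+\beta})$-spanner, a source $s$ and a terminal $q$. Since $\|sq\|\le2+3\eps$, a shortest $sq$-path has length at most $2+8\eps$. Let $p$ be its second vertex.
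\begin{itemize}
\item If $p$ were a source, the path would have length at least $2+20\eps$.
\item If $p$ were a terminal other than $q$, it would have length at least $2+\Omega(\sigma\eta10^{-h})>2+8\eps$.
\item If $p$ were the relay or a hub not covering $q$, then by~\eqref{eq:detour} it would have length at least $(1+\eps)\|sq\|+\eps\tau/2>(1+\eps+\eps^{1+\beta})\|sq\|$.
\end{itemize}
So $p=q$, or $p$ is a hub covering $q$. Take the hubs adjacent to $s$, together with one covering hub for each terminal adjacent to $s$. These form a cover. Hence each of the $M$ sources has at least $\opt$ edges to hubs and terminals, each of length at least $0.99$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Embed $\R^4$ in $\R^d$. By Lemma~\ref{lem:embed}, a $(1+\eps^\beta,\kappa)$-instance optimal algorithm for either cost estimates $\opt$ within a factor $O(\kappa)$ in $2^{O(h)}$ time. By Lemma~\ref{lem:prefix}, an estimate within a suitable factor $2^{\Omega(k)}$ decides 3SAT, where $h=2^{O(k)}+O(k\log n_0)$.

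For constant $\kappa$, a constant $k$ suffices, and the total time is polynomial. For the second assertion, choose $k=\Theta(\log\log n_0)$ with $m\le\log n_0$. Then $\log(1/\eps)=O(h)=O(\log n_0\log\log n_0)$. The gap is $(\log n_0)^{\Omega(1)}=(\log(1/\eps))^{\Omega(1)}$, and the time is $n_0^{O(\log\log n_0)}$.
\end{proof}

\end{document}
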